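\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\E}{\mathbb{E}}
\setlist{itemsep=0.1em, topsep=0.2em}

\title{Routing permutations on the hypercube in the optimal number of steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose each vertex of the $n$-dimensional hypercube holds a packet, the packets are addressed to distinct vertices, and in one step an edge can carry one packet in each direction. We show that, for large $n$, all packets can be delivered in $n$ steps in such a way that no vertex ever holds more than a constant number of them. The same number of steps suffices for $cn$ permutations at once, where $c>0$ is an absolute constant. As $n$ is the diameter, this determines the off-line routing time of large hypercubes exactly. The best previous bound, for a single permutation, was $n + O(\sqrt{n \log n})$, due to V\"ocking [STOC 2001, pp.\ 530--539].
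\end{abstract}

\section{Introduction}

Store-and-forward routing on the hypercube is one of the classical problems of parallel computation \cite{leighton92,valiant81}. Let $Q_n$ be the graph on $\{0,1\}^n$ in which two vertices are adjacent if they differ in one coordinate, and regard each edge as a pair of opposite \emph{arcs}. We are given a family of packets, each with a \emph{source} and a \emph{target}. In step $i$, which takes place between times $i-1$ and $i$, each packet either waits or crosses an arc leaving its current vertex, and no arc may be crossed by two packets. The family is an \emph{$h$-relation} if each vertex is the source of at most $h$ packets and the target of at most $h$ packets. In particular, a permutation is a $1$-relation. The whole family is known in advance, and we ask how many steps are needed to bring every packet to its target. The \emph{queue size} of a routing is the largest number of packets which are on the same vertex at the same time.

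A packet addressed to the antipode of its source needs $n$ steps. In the other direction, simulating the Bene\v{s} network \cite{benes65} routes any permutation in $2n-1$ steps with queue size $1$. Laing and Krumme \cite{laing03} verified that $n$ steps suffice with queue size $1$ when $n \le 4$, and deduced the bound $2n-4$ for larger $n$. If the queue size is not restricted then $n$ steps are known to suffice in some further small dimensions, for example for $n \le 8$ \cite{seifert96}. The factor $2$ was removed by V\"ocking \cite{vocking01}, who showed that every permutation can be routed in
$$
    n + O\big(\sqrt{n \log n}\big)
$$
steps. He also proved that for randomised oblivious on-line algorithms the answer is $n + \Theta(n/\log n)$. As far as we know, it has remained open whether $n$ steps, or even $n+O(1)$ steps, suffice for large $n$. On the two-dimensional grid, routing time equal to the diameter was achieved with constant queue size by Leighton, Makedon, and Tollis \cite{leighton95}. We obtain the same for the hypercube, and for many permutations simultaneously.

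\begin{theorem} \label{thm:main}
There exist $c, C > 0$ such that if $1 \le h \le cn$, then every $h$-relation on $Q_n$ can be routed in $n$ steps with queue size at most $Ch$.
\end{theorem}

The number of steps is best possible, and the other two bounds are best possible up to the constants. Indeed, if every vertex sends $h$ packets to its antipode then the queue size is at least $h$. These packets also need $hn2^n$ arc crossings, and only $n2^n$ are available in each step, so $h \le n$ is necessary. The case $h=1$ of Theorem \ref{thm:main} requires $n \ge 1/c$. In Section \ref{sec:remarks} we add a short argument which gives $n+2$ steps for every $n$, without control of the queue size.

The proof resembles the scheme which Nenadov \cite{nenadov23} used to route permutations on spectral expanders via matchings. There, each step of the routing lives in its own copy of the graph, and each copy is kept in a safe state while a pebble reserves many routes and then releases all but one. The gain is that the density of pebbles handled at once does not decrease with the length of the routes. We need this too, since for $h=cn$ a constant fraction of all arcs may be busy in every step. The safe states in \cite{nenadov23} come from the nonblocking matchings of Feldman, Friedman, and Pippenger \cite{feldman88}, which require much better expansion than the hypercube has. Moreover, a packet at distance $n$ from its target cannot afford a single wrong move or delay. We use fractional reservations, keep the load in each step small, and release the routes gradually.

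We make no attempt to optimise constants. Those hidden in $O(\cdot)$ are absolute.

\section{Reserving and releasing routes}

This section describes what a packet reserves, and shows that many packets can give up most of their reservations at the same time without creating a large load anywhere.

\begin{definition}
A \emph{window} $\omega$ consists of integers $0 \le s < t \le n$ and vertices $u,v$ with $\dist(u,v) = t-s$. Its \emph{length} is $t-s$ and its \emph{steps} are $s+1, \ldots, t$. Its \emph{routes} are the shortest paths from $u$ to $v$, traversed from time $s$ to time $t$.

An \emph{arc slot} is a pair $(e,i)$ of an arc and a step, and a \emph{vertex slot} is a pair $(z,i)$ of a vertex and a time. The \emph{weight} of $\omega$ on $(e,i)$ is the probability that a uniformly random route crosses $e$ in step $i$. For $s<i<t$, its weight on $(z,i)$ is the probability that such a route is on $z$ at time $i$. Its weight on the other vertex slots is $0$. The \emph{load} of a family of windows on a slot is the sum of their weights.
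\end{definition}

A route of a window of length $\ell$ is an ordering of $\ell$ coordinates. Hence the non-zero weights in its $j$-th step equal $1/\big(\ell\binom{\ell-1}{j-1}\big)$, and those at time $s+j$ equal $1/\binom{\ell}{j}$. This gives the first two of the following properties. The third is immediate from the definition.
\begin{enumerate}[(W1)]
    \item \label{w:sum} The weights add up to less than $2\ell$, and every non-zero weight on a vertex slot is at least $2^{-\ell}$.
    \item \label{w:small} Every weight is at most $1/\ell$. On arc slots outside the first and the last step of the window, every weight is at most $2/\ell^2$.
    \item \label{w:cut} Let $s<\tau<t$, and let $z$ be chosen uniformly among the vertices which the routes visit at time $\tau$. \emph{Cutting} $\omega$ at $(z,\tau)$ replaces it by the window from $u$ at time $s$ to $z$ at time $\tau$ and the window from $z$ at time $\tau$ to $v$ at time $t$. The probability of cutting at $(z,\tau)$ is the weight of $\omega$ on this slot. On every slot which is not a vertex slot at time $\tau$, the expected load of the two new windows equals the weight of $\omega$.
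\end{enumerate}

We use the Lov\'asz Local Lemma in the following form. It follows from the general one \cite[Lemma 5.1.1]{alon16} and the inequality $1-x \ge e^{-2x}$ for $0 \le x \le 1/2$.

\begin{lemma} \label{lemma:lll}
Consider finitely many events, where each event $B$ is determined by at most $k_B$ variables from a family of independent random variables. Suppose there are $x_B \in [0,1/2]$ and $y \ge 0$ such that $\Pr(B) \le x_B e^{-2yk_B}$ for every $B$, and for every variable the sum of $x_B$ over the events involving it is at most $y$. Then with positive probability none of the events occurs.
\end{lemma}

Let $O_1, \ldots, O_N$ be disjoint non-empty finite sets, whose elements we call \emph{options}, and suppose that their union $O$ is partitioned into \emph{bins}. A \emph{selection} is a set containing exactly one option from each $O_i$. For a function $a$ on $O$ and $S \subseteq O$ we write $a(S) = \sum_{o \in S} a(o)$. We denote by $\E[a]$ the expectation of $a(S)$ for a uniformly random selection $S$, and by $\nu_\beta$ the expectation of $|S \cap \beta|$ for a bin $\beta$.

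The next lemma is our main tool. Part \ref{sel:rows} on its own is close to a result of Harris and Srinivasan \cite{harris19}. We need both parts to hold for the same selection, so we give a proof. It uses repeated halving, a standard tool in discrepancy theory \cite{lovasz86}.

\begin{lemma} \label{lemma:selection}
There exist $K \ge 2$ and $D_0$ such that the following holds for $D \ge D_0$. Let $R$ be a finite set, and for each $r \in R$ let $a_r \colon O \to [0,\alpha_r]$, where $\alpha_r \ge D^{-2}$. If $\sum_{r \in R} a_r(o) \le D$ for every option $o$, then there is a selection $S$ such that
\begin{enumerate}[(i)]
    \item \label{sel:bins} $|S \cap \beta| \le K(\nu_\beta + 1)$ for every bin $\beta$, and
    \item \label{sel:rows} $a_r(S) \le (1 + D^{-1/20})\, \E[a_r] + D^{1/4}\alpha_r$ for every $r \in R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta = D^{-1/10}$. For $r \in R$ and an integer $j \ge 0$, let $f_{r,j}(o) = 2^j a_r(o)/\alpha_r$ if this number lies in $(1/2,1]$, and $f_{r,j}(o)=0$ otherwise. Then $a_r = \alpha_r \sum_j 2^{-j} f_{r,j}$, and only finitely many $f_{r,j}$ are non-zero. If $f_{r,j}(o) \ne 0$ then $a_r(o) > 2^{-j-1}D^{-2}$, so for fixed $o$ and $j$ this happens for at most $2^{j+1}D^3$ values of $r$. Set
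$$
    b_{r,j} = (1+\delta)\, \E[f_{r,j}] + (j+1) D^{2/9}.
$$

Let $M \ge \max_i |O_i|/\delta$ be a power of two. Replace each $O_i$ by a set of exactly $M$ copies of its options, with each option copied at most $\lceil M/|O_i| \rceil \le (1+\delta)M/|O_i|$ times. From now on the copies count as distinct options, and they inherit their bins and function values. Each bin $\beta$ now contains at most $2M\nu_\beta$ options, and the sum of $f_{r,j}$ over all options is at most $Mb_{r,j}$.

For $m = M/2, M/4, \ldots, 1$ we reduce the number of options in each set from $2m$ to $m$. Suppose that before such a reduction the sum of each $f_{r,j}$ over the remaining options is at most $2m\Gamma b_{r,j}$, for some $\Gamma \ge 1$. We claim that the reduction can be done so that
\begin{enumerate}[(a)]
    \item \label{half:bins} a bin with $\sigma$ remaining options keeps at most $(1+m^{-1/8})\sigma/2 + 2$ of them, and
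    \item \label{half:rows} the sum of each $f_{r,j}$ becomes at most $(1+\delta m^{-1/8})\, m \Gamma b_{r,j}$.
\end{enumerate}

Pair up the options within each set, and call these pairs red. Pair up the options within each bin, leaving at most one unpaired, and call these pairs blue. Together the pairs form a union of alternating paths and even cycles, possibly of length two. Let $\ell = \lceil m^{1/8} \rceil \le 2m^{1/8}$. Along each path or cycle, divide the blue pairs into \emph{groups} of $\ell$ consecutive ones, with fewer than $\ell$ left over. Also divide the $k$ blue pairs of each bin into $\lceil k/\ell \rceil$ \emph{parts} of size at most $\ell$. Any $g$ groups meet at least $g$ parts, so by Hall's theorem we can delete one blue pair from each group while deleting at most one from each part.

After the deletion, each component contains at most $3(\ell-1)$ blue pairs, and hence at most $6\ell$ options. It is connected and bipartite. Keep one of its two colour classes, chosen uniformly at random and independently of the other components. Exactly one option of each red pair is kept, so each set is left with $m$ options. Exactly one option of each undeleted blue pair is kept as well. Thus a bin with $k \le \sigma/2$ blue pairs keeps at most $k + \lceil k/\ell \rceil + 1$ options, and \ref{half:bins} always holds.

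Fix $r$ and $j$, and write $b = \Gamma b_{r,j}$. The sum of $f_{r,j}$ over the kept options has expectation at most $mb$. Each component contributes an independent amount in $[0,w]$, where $w \le 6\ell$ is the sum of $f_{r,j}$ over that component. The squares of these numbers $w$ add up to at most $12\ell mb$. By Hoeffding's inequality, \ref{half:rows} fails for $f_{r,j}$ with probability at most
$$
    \exp\left( - \frac{2 (\delta m^{7/8} b)^2}{12 \ell m b} \right) \le x_{r,j}^2, \qquad \text{where } x_{r,j} = \exp\big( -\delta^2 m^{5/8} b / 24 \big).
$$
As the non-zero values of $f_{r,j}$ exceed $1/2$, this event involves at most $4mb$ components. Let $y = \delta^2 m^{-3/8}/192$, so that $x_{r,j} = e^{-2y \cdot 4mb}$. With $\theta = m^{5/8}D^{1/45}/24$ we have $x_{r,j} \le e^{-(j+1)\theta} \le 1/2$. The sum of $x_{r,j}$ over the events involving a given component is therefore at most
$$
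    6\ell \sum_{j \ge 0} 2^{j+1} D^3 e^{-(j+1)\theta} \le 48\, m^{1/8} D^3 e^{-\theta} \le y.
$$
These inequalities hold for all $m \ge 1$ once $D_0$ is large. Lemma \ref{lemma:lll} now gives the claim.

Let $S$ be the selection which remains at the end. By \ref{half:bins}, the number of options in a bin divided by the number of options per set changes in one reduction from $\rho$ to at most $(1+m^{-1/8})\rho + 2/m$. Initially $\rho \le 2\nu_\beta$. Since $m$ runs through powers of two, we have $\sum_m m^{-1/8} < 13$ and $\sum_m 2/m < 4$, which gives \ref{sel:bins} with $K = 4e^{13}$. By \ref{half:rows} we have $f_{r,j}(S) \le e^{13\delta} b_{r,j}$, and so
$$
    a_r(S) \le e^{13\delta} \Big( (1+\delta)\,\E[a_r] + \alpha_r D^{2/9} \sum_{j \ge 0} (j+1)2^{-j} \Big).
$$
The last sum equals $4$, and \ref{sel:rows} follows for large $D_0$.
\end{proof}

We apply Lemma \ref{lemma:selection} only in the following situation.

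\begin{lemma} \label{lemma:release}
Let $\lambda$ be sufficiently large. Suppose that each option consists of two windows with no common step, each of length at least $\lambda/4$ and of total length at most $\lambda$. Then there is a selection which satisfies Lemma \ref{lemma:selection}\ref{sel:bins} and whose windows put load at most
$$
    (1+\lambda^{-1/20})\mu + \lambda^{-2/3}
$$
on each slot, where $\mu$ is the expected load of that slot under a uniformly random selection. For an arc slot whose step is not the first or the last step of any window in any option, $\lambda^{-2/3}$ can be replaced by $\lambda^{-5/3}$.
\end{lemma}

\begin{proof}
Let $R$ be the set of slots, and let $a_r(o)$ be the load of the two windows of $o$ on $r$. At most one of the two contributes to it. By \ref{w:sum} we can take $D = 2\lambda$. By \ref{w:small} we can take $\alpha_r = 4/\lambda$ in general, and $\alpha_r = 32/\lambda^2$ for the slots in the last sentence of the lemma. Then $D^{1/4}\alpha_r$ is $O(\lambda^{-3/4})$ and $O(\lambda^{-7/4})$, respectively.
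\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $q$ be a sufficiently large power of two, and let $c>0$ be sufficiently small in terms of $q$. Note that $n \ge 1/c$ is then large in terms of $q$.

\begin{definition}
A vertex $w$ is \emph{admissible} for a packet with source $x$ and target $y$ if the following holds:
\begin{itemize}
    \item $\dist(x,w) + \dist(w,y) \le n$,
    \item both $\dist(x,w)$ and $\dist(w,y)$ are at least $n/4$, and
    \item $\dist(x,w)$ is divisible by $q$.
\end{itemize}
\end{definition}

An admissible vertex determines two windows, which we call \emph{legs}. The first leg goes from $x$ to $w$ and starts at time $0$. The second goes from $w$ to $y$ and starts at the largest multiple of $q$ which is at most $n - \dist(w,y)$. By the first and the third condition, the second leg does not start before the first one ends. It ends at time $n-g$ for some $0 \le g < q$. The packet waits on $w$ between the legs, and on $y$ after them.

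We call step $i$ \emph{special} if $i-1$ or $i$ is divisible by $q$, or if $i > n-q$. The first and the last step of a leg are special. We shall only cut windows at times divisible by $q$, so the same is true for every window which appears in the proof.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first choose the legs, then cut them into windows of bounded length, and finally choose one route in each window.

\medskip\noindent\emph{Choosing the legs.}
We start by showing that each packet has at least $2^n/(3q)$ admissible vertices. Let $d = \dist(x,y)$, and let $w$ be a uniformly random vertex. Among the coordinates in which $w$ differs from $x$, let $U$ count those where $x$ and $y$ agree and let $U'$ count the others. Then $U \sim \mathrm{Bin}(n-d,1/2)$ and $U' \sim \mathrm{Bin}(d,1/2)$ are independent, and
$$
    \dist(x,w) = U+U', \qquad \dist(x,w)+\dist(w,y) = d + 2U.
$$
The first condition reads $U \le (n-d)/2$, so it holds with probability at least $1/2$. One of $U$ and $U'$ has at least $n/2$ trials. After conditioning on the other one, the first condition restricts it to an interval, possibly empty. Its distribution is unimodal with point probabilities $O(n^{-1/2})$, and any two residue classes modulo $q$ interlace. Hence, within an interval, the probabilities of any two residue classes differ by $O(n^{-1/2})$. It follows that the first and the third condition both hold with probability at least $1/(2q) - O(n^{-1/2})$. The second fails with probability at most $2e^{-n/8}$, and the claimed bound follows.

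Next we estimate the expected load when each packet picks an admissible vertex uniformly at random. Consider a uniformly random shortest path from $x$ to a uniformly random vertex of $Q_n$. Given that its length is at least $j$, the following holds by symmetry.
\begin{itemize}
    \item After $j$ moves, it is on a uniformly random one of the $\binom{n}{j}$ vertices at distance $j$ from $x$. A fixed vertex is among these for $\binom nj$ choices of $x$.
    \item Its $j$-th arc is a uniformly random one of the $n\binom{n-1}{j-1}$ arcs which lead from distance $j-1$ to distance $j$ from $x$. A fixed arc is among these for $\binom{n-1}{j-1}$ choices of $x$.
\end{itemize}
Each $x$ is the source of at most $h$ packets, and conditioning on admissibility increases probabilities by a factor of at most $3q$. So the first legs put expected load at most $3qh$ on each vertex slot and at most $3qh/n$ on each arc slot. Reading the second legs backwards from the targets gives the same bounds for each of the $q$ possible values of $g$. Altogether, the expected load is at most $6q^2h$ on vertex slots and at most $6q^2h/n \le 6q^2c$ on arc slots.

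Apply Lemma \ref{lemma:release} with $\lambda = n$. The options of a packet are the pairs of legs given by its admissible vertices, and two options lie in the same bin if they come from the same vertex $w$. There are at most $h2^n$ packets, so $\nu_\beta \le 3qh$ for every bin. We thus obtain two legs for each packet, and
\begin{equation} \label{eq:waiting}
    \text{each vertex is chosen as $w$ by at most $K(3qh+1)$ packets.}
\end{equation}

\medskip\noindent\emph{Cutting the windows.}
Let $\lambda_j = (3/4)^j n$. We perform one \emph{round} for each $j = 0,1,\ldots$ with $\lambda_j \ge q^2$. Before round $j$ all windows have length at most $\lambda_j$, which is true for $j=0$.

Let $T_j$ be the power of two with $\lambda_j/16 < T_j \le \lambda_j/8$, and note that $q$ divides $T_j$. For each window of length greater than $3\lambda_j/4$, fix an odd multiple $\tau$ of $T_j$ within distance $T_j$ of the middle of its time interval. Cutting the window at time $\tau$ gives two windows of lengths between $\lambda_j/4$ and $5\lambda_j/8$. Take the possible cuts $(z,\tau)$ as the options of this window, and put two options in the same bin if they cut at the same vertex slot. Apply Lemma \ref{lemma:release} with $\lambda = \lambda_j$ and make the selected cuts. All windows now have length at most $\lambda_{j+1}$. After the last round they all have length less than $q^2$.

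Let us see what happens to the loads. The values of $\lambda$ for which we used Lemma \ref{lemma:release} are $n, \lambda_0, \lambda_1, \ldots$, all at least $q^2$. As the $\lambda_j$ form a geometric sequence and $q$ is large, these values satisfy
\begin{equation} \label{eq:sums}
    \prod_\lambda (1+\lambda^{-1/20}) \le 2, \qquad \sum_\lambda \lambda^{-2/3} = O(q^{-4/3}), \qquad \sum_\lambda \lambda^{-5/3} = O(q^{-10/3}).
\end{equation}
By \ref{w:cut}, a uniformly random selection of cuts preserves the load of an arc slot in expectation. Thus round $j$ changes such a load from $\mu$ to at most $(1+\lambda_j^{-1/20})\mu + \lambda_j^{-2/3}$, with $\lambda_j^{-5/3}$ as the last term if the step is not special. By \eqref{eq:sums}, the final load of an arc slot $(e,i)$ is at most
\begin{equation} \label{eq:arcs}
    12q^2c + \begin{cases} O(q^{-4/3}) & \text{if $i$ is special,} \\ O(q^{-10/3}) & \text{otherwise.} \end{cases}
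\end{equation}

For a vertex slot $(z,i)$, let $V(z,i)$ be its current load plus the number of cuts made at $(z,i)$ so far. By \ref{w:cut}, this quantity is also preserved in expectation. If no window is cut at time $i$ in round $j$, then the round changes it from $V$ to at most $(1+\lambda_j^{-1/20})V + \lambda_j^{-2/3}$. Otherwise we also use the bound for the bin $(z,i)$, and the new value is at most $KV + K + 1$. The second case requires $T_j$ to be the largest power of two dividing $i$. As $(4/3)^3 > 2$, it occurs in at most three rounds. By \eqref{eq:sums}, at the end we have
\begin{equation} \label{eq:vertices}
    V(z,i) = O(q^2h).
\end{equation}

\medskip\noindent\emph{Choosing the routes.}
Choose a route in each window uniformly at random and independently. For each pair of distinct windows, let $B$ be the event that their routes cross the same arc in the same step. Fix a window $\omega$. In each of its steps, the weights of $\omega$ on the arc slots add up to $1$. Therefore the sum of $\Pr(B)$ over the events involving $\omega$ is at most the sum, over the steps of $\omega$, of the largest load of an arc slot in that step. There are fewer than $q^2$ such steps, and at most $3q$ of them are special. By \eqref{eq:arcs}, the sum is at most
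$$
    12q^4c + 3q \cdot O(q^{-4/3}) + q^2 \cdot O(q^{-10/3}) \le 1/12.
$$
Since $2e^{-2/3} > 1$, Lemma \ref{lemma:lll} applies with $x_B = 2\Pr(B)$, $k_B = 2$ and $y = 1/6$. Fix routes for which none of the events occurs. Concatenating them takes each packet along its two legs, so we have a routing in $n$ steps.

It remains to bound the number of packets on a vertex $z$ at time $i$. At most $2h$ packets have $z$ as their source or target, and \eqref{eq:waiting} bounds the number of those whose legs meet on $z$. Any other packet on $z$ at time $i$ either had one of its windows cut at $(z,i)$, or has a window with non-zero weight on $(z,i)$. By \ref{w:sum}, in both cases it contributes at least $2^{-q^2}$ to $V(z,i)$. By \eqref{eq:vertices}, the queue size is $O(2^{q^2}q^2h)$, and $q$ is an absolute constant.
\end{proof}

\section{Concluding remarks} \label{sec:remarks}

Our use of windows resembles reserving many routes and giving back the unused ones, an idea which Nenadov \cite{nenadov23} attributes to Johannsen. Running it in a separate copy of the graph for each step is the contribution of \cite{nenadov23}. Random intermediate vertices go back to Valiant and Brebner \cite{valiant81}, and V\"ocking \cite{vocking01} showed that they can be chosen so that all routes have length at most $n$. Applying the Local Lemma on shorter and shorter time intervals is the method of Leighton, Maggs, and Rao \cite{leighton94}, see also Rothvo{\ss} \cite{rothvoss13}. In these two papers and in \cite{vocking01}, the paths are fixed first and collisions are avoided by delaying packets. Here collisions are avoided only by changing the order in which a packet corrects its coordinates, and this costs no time.

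Theorem \ref{thm:main} says nothing about small $n$. For a single permutation and unrestricted queue size, the colouring behind the Bene\v{s} network \cite{benes65}, V\"ocking's idea of comparing an intermediate vertex with its antipode, and a parity argument together give a bound which is valid in every dimension.

\begin{proposition}
For every $n$, every permutation of $Q_n$ can be routed in $n+2$ steps.
\end{proposition}

\begin{proof}
Replace each packet by two \emph{twins}. We give each twin an intermediate vertex $w$, one coordinate at a time, so that the two twins of a packet always receive opposite bits. Before coordinate $i$ is chosen, the following holds for all $u \in \{0,1\}^{i-1}$ and $z \in \{0,1\}^{n-i+1}$. Among the twins whose bits so far are $u$, exactly two have a source ending in $z$ and exactly two have a target ending in $z$.

These twins are thus the edges of a $2$-regular bipartite multigraph between source endings and target endings. We use a proper edge-colouring of it with colours $0$ and $1$ as coordinate $i$, which preserves the property. For $i=1$ the twins of a packet are parallel edges, so they receive opposite bits. For $i>1$ we colour the multigraphs with $u_1=0$, and take the opposite colouring in the identical multigraph of the complement of $u$.

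Each twin goes to $w$ by correcting coordinates in the order $1, \ldots, n$, and then to its target by correcting them in the order $n, \ldots, 1$. Of the two twins which are on the vertex $(u,z)$ when they come to coordinate $i$ on the first leg, exactly one changes this coordinate. Hence the first legs are arc-disjoint. Read backwards, the same argument applies to the second legs. The lengths of the routes of the two twins of a packet add up to $2n$, so the packet can follow one of length at most $n$.

Let it start at time $0$ or $1$, so that on the first leg the time and the number of ones in its current vertex have the same parity. Let it wait for one step on $w$. On the second leg these parities are then different. So a first leg and a second leg never cross the same arc in the same step, and every packet arrives by time $n+2$.
\end{proof}

Our constant $C$ is very large, and the method does not appear to reach the queueless model studied by Ramras \cite{ramras93} and by Laing and Krumme \cite{laing03}, in which every vertex must be occupied at all times. We therefore leave open whether $C = 1$ is possible for permutations. In other words, is every permutation of $Q_n$ a product of $n$ permutations, each of which moves every vertex by distance at most one?

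\end{document}
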